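# Fibered cones, entropies and strata of abelian differentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Farb asked for upper and lower bounds on the minimal entropy of pseudo-Anosov maps with prescribed singularities. We treat this problem for all strata of abelian differentials. If a stratum of genus $g$ has zeros of exactly $r$ different orders, then its minimal entropy lies between $r/(38g)$ and $C(r\log g)^{26}/g$. We also prove that the minimal entropy tends to zero as $g\to\infty$, at a polynomial rate that is uniform over all strata.

## 1. Introduction

Let $\Sigma_g$ be a closed orientable surface of genus $g\ge 2$. A pseudo-Anosov homeomorphism $f$ of $\Sigma_g$ has a dilatation $\lambda(f)>1$, and $\log\lambda(f)$ is its *entropy*. Penner [Pen91] showed that the least entropy in genus $g$ is comparable to $1/g$.

We call $f$ *orientable* if its invariant foliations are orientable. They are then defined by an abelian differential, and the orders of its zeros form a partition $\kappa$ of $2g-2$. By Masur and Smillie [MS93], every partition occurs. We set
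$$\ell(\kappa)=\min\{\log\lambda(f)\mid f \text{ is an orientable pseudo-Anosov map with partition }\kappa\}.$$
This is the length of the shortest closed Teichmüller geodesic in the stratum $\mathcal H(\kappa)$. Farb [Far06, Problem 7.5] asked for upper and lower bounds on the minimal entropy for each singularity type.

Boissy and Lanneau solved the problem for the hyperelliptic components of $\mathcal H(2g-2)$ and $\mathcal H(g-1,g-1)$. In those components every dilatation exceeds $\sqrt2$ [BL12], and the minimum is known exactly [BL17]. Thus Penner's asymptotics can fail in a component of a stratum. On the other hand, the families of [HK06], [Hir10] and the appendix of [BL12] have entropy tending to zero, but they lie in very special strata. For small genus see [LT11]. To our knowledge, no upper bound tending to zero was known for general $\kappa$.

Write $r(\kappa)$ for the number of distinct parts of $\kappa$. Throughout, $C,C_0,C_1,\dots$ denote absolute constants, and $C$ may change from line to line. Our main result says that $r(\kappa)$ governs the minimal entropy.

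**Theorem 1.1.** *For every $g\ge2$ and every partition $\kappa$ of $2g-2$,*
$$\frac{r(\kappa)}{38\,g}\ \le\ \ell(\kappa)\ \le\ C\,\frac{(r(\kappa)\log g)^{26}}{g}.$$

In particular, along any sequence of strata with $g\to\infty$, we have $\ell(\kappa)=g^{-1+o(1)}$ if and only if $r(\kappa)=g^{o(1)}$. The lower bound follows quickly from known volume estimates, as in [ALM16]. The main work is the upper bound.

The number $r(\kappa)$ can be of order $\sqrt g$. The next result covers this range as well, and shows that no sequence of whole strata behaves like the hyperelliptic components.

**Theorem 1.2.** *For every $g\ge3$, with the maximum taken over all partitions of $2g-2$,*
$$\frac1{38\sqrt g}\ \le\ \max_\kappa \ell(\kappa)\ \le\ C g^{-1/250}.$$

Some unbounded factor is needed in the upper bound of Theorem 1.1, even when $r(\kappa)=1$.

**Theorem 1.3.** *We have $\ell(2g-2)\le C(\log g)/g$, and $g\,\ell(2g-2)\to\infty$ as $g\to\infty$.*

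Our method comes from the work of Hirose and Kin [HK22] on fibered $2$-fold branched covers. They add an auxiliary strand to a braid, move to another fiber in the fibered cone of its mapping torus, and erase the strand again. The entropy becomes small while a topological invariant, in their case a $3$-manifold, stays under control. We add many auxiliary periodic orbits to an affine map of a square-tiled surface. We then choose a fiber on which the auxiliary orbits give regular points and the other orbits give the prescribed zeros. Unlike in [HK22], the mapping torus varies, so continuity of Fried's entropy function is replaced by a direct count of closed orbits.

The use of fibered cones to obtain small entropy goes back to McMullen [McM00], and prongs are computed from boundary slopes in [Hir10]. Logarithmic factors caused by short periodic orbits appear in Tsai [Tsa09]. We follow Yazdi [Yaz20] in using Iwaniec's theorem to meet coprimality conditions.

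The exponents $26$ and $1/250$ have not been optimized. We expect the following.

**Conjecture 1.4.** *For every $\kappa$ we have $\ell(\kappa)\le C\,r(\kappa)(\log g)/g$.*

Farb's problem also concerns non-orientable foliations, which we do not treat. Nor do we control the spin parity of our examples.

**Question 1.5.** *Does the minimal entropy tend to zero uniformly over all non-hyperelliptic components of strata of abelian and holomorphic quadratic differentials?*

Section 2 collects facts on fibered cones and some arithmetic. In Section 3 we introduce systems of rings and construct a pseudo-Anosov map from each system. In Section 4 we design systems with prescribed zeros and prove Theorems 1.1–1.3.

## 2. Background and preliminaries

### 2.1. Zeros and types

A point has *angle* $q$ if its cone angle is $2\pi q$, that is, if the foliations have $2q$ prongs there. For $q\ge2$ it is a zero of order $q-1$. For $q=1$ it is a regular point.

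A *type* of $\kappa$ is a pair $(q,m)$ such that $\kappa$ has exactly $m\ge1$ zeros of angle $q$. Its *weight* is $qm$. There are $r(\kappa)$ types, and the sum of their weights lies between $2g-1$ and $4g-4$.

### 2.2. Fibered cones

Let $f$ be an affine homeomorphism of a closed translation surface $X$ whose derivative has determinant $1$ and trace greater than $2$. Then $f$ is pseudo-Anosov (Anosov if $X$ is a torus) and preserves the orientations of its foliations. Let $P$ be a nonempty finite invariant set containing the zeros. Replace each point of $P$ by its circle of directions, and let $M$ be the resulting compact mapping torus. Let $\mathscr C\subset H^1(M;\mathbb R)$ be the open fibered cone containing the class $a_0$ of this fibration [Thu86].

**Theorem 2.1** (Fried [Fri79, Fri82]; see also [McM00, LMT21]).

1. *The closure of $\mathscr C$ consists of the classes that are nonnegative on all closed orbits of the suspension flow.*
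2. *A primitive integral class $a\in\mathscr C$ is dual to a connected cross section of the flow. The first return map is pseudo-Anosov, and its foliations are cut out by the suspensions of the foliations of $f$.*

An orbit in $P$ consisting of points of angle $q$ gives a boundary torus of $M$. Suppose that, for each such orbit, the first return to one of its points fixes all prongs. Then the suspended unstable prongs meet the torus in $2q$ parallel closed orbits. Let $\mathbf l$ be one of them and let $\mathbf m$ be a boundary circle of the original fiber. These curves form a basis of the homology of the torus.

**Lemma 2.2.** *Let $a\in\mathscr C$ be primitive and integral. Collapsing the boundary circles of its cross section gives an orientable pseudo-Anosov map $f_a$ of a closed surface (Anosov if the surface is a torus). Each boundary torus gives $d=\gcd(a(\mathbf l),a(\mathbf m))$ points of angle $q\,a(\mathbf l)/d$. There are no other zeros.*

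*Proof.* The cross section meets the torus in $d$ parallel circles, each of which crosses $\mathbf l$ exactly $a(\mathbf l)/d$ times. Each circle therefore carries $2q\,a(\mathbf l)/d\ge2$ prongs. The suspended foliations are coorientable and are nonsingular in the interior of $M$. ∎

### 2.3. Counting closed orbits

Let $Y$ be a finite $2$-complex with oriented edges that is a deformation retract of $X\setminus P$. Let $\xi$ be a real $1$-cocycle on $Y$ with integral periods, and let $\widetilde Y$ be the associated $\mathbb Z$-cover, possibly disconnected. Each vertex of $\widetilde Y$ has a real *level*, which changes by $\xi(e)$ along an edge $e$ and by $1$ under the generating deck transformation. The level of an edge is the smaller of the levels of its endpoints.

Suppose that $f$ is represented by a cellular map of $Y$ with a lift $\tilde f$ that commutes with the deck group. Assume that $\tilde f$ sends each edge to a positively oriented edge path and, on cellular chains, sends each $2$-cell to a single $2$-cell with coefficient $+1$. The mapping torus of $\tilde f$ defines an integral class $a\in H^1(M)$ that restricts to $[\xi]$ on the fiber.

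Each occurrence of an edge $e'$ in the image of an edge $e$ is called an *arrow* $e\to e'$. Its *delay* is the level of that occurrence in $\tilde f(\tilde e)$ minus the level of $\tilde e$. The delay of a path of arrows is the sum of the delays of its arrows.

**Lemma 2.3.** *Suppose that $a$ is primitive and that all arrows have delay at least $1$. Then $a\in\mathscr C$. If $h>0$ and the sum of $\exp(-h\cdot\mathrm{delay})$ over all finite paths of arrows converges, then $\log\lambda(f_a)\le h$.*

*Proof.* Let $A_i$ be the matrix of $\tilde f$ on $i$-chains, over $\mathbb Z[s^{\pm1}]$. The Lefschetz formula in the cover [Fri83] reads
$$\sum_{z\in \mathrm{Fix}(f^p)}\mathrm{ind}(z)\,s^{a(\gamma_z)}=\operatorname{tr}A_0^p-\operatorname{tr}A_1^p+\operatorname{tr}A_2^p .$$
Here $z$ ranges over the surface with boundary, and $\gamma_z$ is the closed orbit of length $p$ through $z$.

Interior fixed points have index $-1$. A boundary fixed point has index $-1$ if it is a stable direction and index $0$ if it is an unstable direction. The first and third traces have nonnegative coefficients. Hence the number of fixed points of index $-1$ with $a(\gamma_z)=d$ is at most the number of closed paths of $p$ arrows with delay $d$.

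Closed orbits on the same boundary torus are parallel, so $a(\gamma)\ge a_0(\gamma)$ for every closed orbit $\gamma$. By Theorem 2.1, $a=a_0+(a-a_0)\in\mathscr C$. If the stated sum converges, there are $O(e^{hT})$ closed orbits with $a(\gamma)\le T$. The periodic orbits of $f_a$ have exponential growth rate $\log\lambda(f_a)$, which proves the bound. ∎

### 2.4. Arithmetic facts

We use the following results.

* **Iwaniec** [Iwa78]. Any $C\log^2(2n)$ consecutive integers include one coprime to $n$.
* **Chebyshev.** For large $x$, the interval $[x/2,x]$ contains at least $x/(C\log x)$ primes. For $2\le n\le 2g$, the least prime not dividing $n$ is less than $C_0\log g$, where $C_0\ge1$.
* **Farey sequences.** If $c/d<a/q<c'/d'$ are consecutive terms of a Farey sequence, then $d\equiv a^{-1}$ and $d'\equiv-a^{-1}\pmod q$.

## 3. Systems of rings

A *ring* consists of a positive integer $\mu$ and a cyclic sequence of *entries*. The entry $j$ has a *height* $v_j\ge1$ and a *charge* $k_j\ge0$. The *step* from $j$ to $j+1$ has a *slope* $t_j$. All these numbers are integers, and the total charge $K=\sum k_j$ is at least $2$. We put
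$$\delta_j=t_j-t_{j-1}-k_j\mu,\qquad W=\sum_j k_j(v_j+\mu)-\mu .\tag{3.1}$$
The *residue* of the entry $j$ is $\delta_j \bmod v_j$. The entry is *regular* if its residue is zero.

A *system* is a finite family of rings whose steps are partitioned into *bundles*. A bundle of *size* $q$ consists of $q$ steps in distinct rings, with a common initial height $v$ and a common terminal height $v'$. Their slopes are all positive, all negative or all zero, and
$$v'-v=b\cdot(\text{sum of the slopes})$$
for a specified integer $b\ge1$, the *exponent*. A bundle of size at least $2$ is a *merge*. We require the following.

* **(S1)** The merges connect all the rings, and no two merges share an entry. Each entry at an end of a merge is regular and has charge $0$.
* **(S2)** If there is more than one ring, then $K$ divides $\mu$ in every ring.
* **(S3)** The sum $L$ of $bq$ over the steps of a ring is the same for all rings.
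* **(S4)** Some entry has height $1$.

A step is *plain* if it forms a bundle of size $1$ and exponent $1$. An entry between two plain steps has residue
$$v_{j-1}+v_{j+1}-k_j\mu \pmod{v_j}.\tag{3.2}$$

We say that a pair $(w,\delta)$ *yields* $\gcd(w,\delta)$ points of angle $w/\gcd(w,\delta)$. The *zeros of a system* are the points of angle at least $2$ in the following list:

* for each entry not at an end of a merge, the points yielded by $(v_j,\delta_j)$;
* for each ring, the points yielded by $(W,\mu)$;
* for each merge of size $q$ between heights $v$ and $v'$, exactly $v+v'$ points of angle $q$.

Given an integer $N\ge1$, call an entry *small* if its height is less than $N$. A system is *$N$-isolated* if $\mu/K\ge N$ in every ring, and every small entry has positive charge and is joined by plain steps to neighbors that are not small.

**Theorem 3.1.**

1. *For every system there is an orientable pseudo-Anosov map of a closed surface whose zeros are those of the system. In particular, their total order is even.*
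2. *Suppose that the system is $N$-isolated. Let $Z\ge2$ be an upper bound for $N$, $L$, the number of rings and their total charges. Then this map has entropy at most $C(\log Z)/N$.*

**Example 3.2.** Let $g\ge4$. Take one ring with $\mu=g$, heights $1$ and $g-2$, both charges $1$, and plain steps. Both entries are regular by (3.2), and $W=2g-1$ is coprime to $\mu$. The ring is $\lfloor g/2\rfloor$-isolated. Hence $\ell(2g-2)\le C(\log g)/g$.

To prove Theorem 3.1 we construct a surface homeomorphism and then a cohomology class on its mapping torus.

Give each ring the torus $(\mathbb R/K\mathbb Z)\times(\mathbb R/\mathbb Z)$ with coordinates $(x,y)$. List its entries in cyclic order as $j_0,\dots,j_{K-1}$, with $j$ repeated $k_j$ times. Let $n$ be the largest number of steps between consecutive members of this cyclic list. Divide each strip $i\le x\le i+1$ into $n$ equal *columns*. Assign the steps between $j_i$ and $j_{i+1}$, in order, to the first columns of this strip. The remaining columns are *idle*.

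Between the columns of the two steps at $j$ lies a closed interval $I_j$ of the $x$-axis. It contains exactly $k_j$ integers, and it is a single point if $k_j=0$.

For each merge, slit the tori along $y=0$ in the corresponding columns and reglue the slits cyclically by affine maps. This gives a closed connected surface $X$. The columns of a bundle of size $q$ form a vertical cylinder of circumference $q$. Let $P$ consist of one point of each $I_j\times\{0\}$, together with the points $(i,1/K)$, $i\in\mathbb Z$, of each torus.

For each ring let $\varphi:\mathbb R\to\mathbb R$ be the continuous function with $\varphi(0)=0$ that is constant across idle columns and increases linearly by $bq$ across the column of a step. Thus $\varphi(x+K)=\varphi(x)+L$. Define
$$H(x,y)=(x+Ky,\,y),\qquad V(x,y)=(x,\,y+\varphi(x)),\qquad f=V\circ H.$$
In the cylinder of a bundle, the displacement of $V$ is measured from its value at the left edge. So $V$ is the $b$-th power of a Dehn twist there. The map $f$ fixes the marked points on $y=0$ and cyclically permutes the points $(i,1/K)$ of each torus.

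**Lemma 3.3.** *The mapping class of $f$ on $(X,P)$ is represented by an affine map of a translation surface with derivative $\left(\begin{smallmatrix}1&L\\1&L+1\end{smallmatrix}\right)$. Its zeros are the ends of the slits, with angle equal to the size of the merge. The first return to each point of $P$ fixes all prongs, and the curve $\mathbf l$ is traced by an upper right quadrant at that point.*

*Proof.* For $0\le s\le1$ put $\varphi_s(x)=(1-s)\varphi(x)+sLx/K$. For $s>0$, move the slits and the marked points on $y=0$ so that their $\varphi_s$-coordinates equal their original $\varphi$-coordinates. Glue the slits by translations in this coordinate, and define $f_s$ using $\varphi_s$. As $s\to0$, the marked point of the entry $j$ tends to a point of $I_j\times\{0\}$. This interval is fixed pointwise by $f$, so the choice of point in it does not matter.

We follow the periodic orbit of each ring through the deformation. Put $c_i=\varphi(i)\in\mathbb Z$ and consider the equations
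$$x_{i+1}-2x_i+x_{i-1}=K(\varphi_s(x_i)-c_i),\qquad x_{i+K}=x_i+K.$$
Their solutions are the minima of the convex coercive function
$$\sum_{i=0}^{K-1}\Big(\tfrac12(x_{i+1}-x_i)^2+K\int_i^{x_i}(\varphi_s(x)-c_i)\,dx\Big).$$
Two minima differ by a translation, and $\varphi_s$ is constant between their corresponding coordinates. For $s>0$ this gives uniqueness. For $s=0$ the solution $x_i=i$ is unique because some strip has no idle column. Hence the solution depends continuously on $s$.

Put $y_i=(x_{i+1}-x_i)/K$, so that $\sum_{i=0}^{K-1} y_i=1$. If $y_i\le0$, then
$$y_{i+1}-2y_i+y_{i-1}=\varphi_s(x_{i+1})-\varphi_s(x_i)-(c_{i+1}-c_i)\le0.$$
A nonpositive minimum would therefore force all $y_i$ to equal it, which is impossible. Since $K\ge2$, we obtain $0<y_i<1$. Also $|\varphi_s(x_i)-c_i|=|y_i-y_{i-1}|<1$, so $x_i$ avoids the merges by (S1). The points $(x_i,y_i)$ thus form an orbit of $f_s$ of period $K$, disjoint from the other marked points.

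It follows that $f$ and $f_1$ have conjugate mapping classes relative to the marked points. In the coordinates $(\varphi_1(x),y)$ the surface is square-tiled. By (S3), $f_1$ is affine with the stated derivative; it is an instance of Thurston's construction [Thu88].

Finally, $\varphi_s$ is nondecreasing. So each $f_s$ sends the germ of an upper right quadrant at a marked point into such a quadrant at the image point. At a fixed point it is the same quadrant, since $H$ fixes its horizontal side and $V$ fixes its vertical side. For $s=1$ each such quadrant contains exactly one unstable prong. This proves the last assertion. ∎

The circle $y=1/K$ divides each column into a lower and an upper cell. Form a graph with a vertex in each cell and three kinds of edges:

* a *horizontal edge* from each cell to its right neighbor;
* a *middle edge* in each column, from the lower cell to the upper cell;
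* a *top edge* in each column that is not idle, going upward across $y=1$.

Each complementary disk contains either one point of $P$ or one unmarked grid point on $y=1/K$. Adding the disks of the second kind gives a deformation retract $Y$ of $X\setminus P$.

Define $\xi$ as follows. On a top edge it is the slope of the step. On a horizontal edge crossing a line $x\in\mathbb Z$, it is $(K-1)\mu/K$ in the lower row and $-\mu/K$ in the upper row. On all other edges it is zero. Then $\xi$ vanishes around the unmarked disks, so it is a cocycle on $Y$.

The periods of $\xi$ are integers. For several rings this follows from (S2). For one ring, both fractional values are congruent to $-\mu/K$ modulo $1$, and the signed number of integer lines crossed by a cycle is divisible by $K$.

**Lemma 3.4.** *The class of $\xi$ extends to a primitive integral class $a\in\mathscr C$. The pair $(a(\mathbf l),a(\mathbf m))$ equals $(v_j,\delta_j)$ at an entry $j$, and $(W,\mu)$ at the periodic orbit of a ring. At an end of a merge, $\delta_j$ is replaced by its sum over the identified entries.*

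*Proof.* We represent $H$ and $V$ by cellular maps $\bar H$ and $\bar V$ that fix all vertices.

The map $\bar H$ fixes horizontal and top edges. It sends a middle edge to the path that follows $n$ edges of the lower row, then a middle edge, then $(K-1)n$ edges of the upper row. Along this path the level rises from $0$ to $(K-1)\mu/K$ at the one integer line in the lower row. It then falls by $\mu/K$ at each of the $K-1$ integer lines in the upper row. So $\bar H$ has a lift fixing all vertices, and its delays are nonnegative.

Let $\beta$ be the vertical cycle of a bundle with heights $v,v'$ and exponent $b$. Then $\xi(\beta^b)=v'-v$. If $v\le v'$, the map $\bar V$ inserts $\beta^b$ at the beginning of every horizontal edge leaving $\beta$. If $v>v'$, it inserts $\beta^b$ at the end of every horizontal edge entering $\beta$. It fixes the middle and top edges.

Put $\eta=\min(v,v')$ on the vertices of $\beta$, and $\eta=v_j$ on the vertices of idle columns in $I_j$. Let $e$ be a horizontal edge from $z$ to $z'$ that crosses a vertical grid line over $I_j$. Write $\bar V(e)=AeB$, where $A$ and $B$ are the inserted loops, possibly trivial. By construction,
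$$\xi(A)=v_j-\eta(z),\qquad \xi(B)=\eta(z')-v_j .$$
Hence $\bar V$ has a lift that raises each vertex over $z$ by $\eta(z)$. The level is monotone along $A$ and $B$, because the slopes in a bundle have a common sign. We conclude:

$(*)$ An arrow of $\bar V$ ending at a horizontal edge over $I_j$ has delay $v_j$. An arrow of $\bar V$ ending at a middle or top edge has delay at least the value of $\eta$ on that column.

Both $H$ and $V$ permute the unmarked grid points on $y=1/K$ and preserve orientation. So the lift of $\bar V\bar H$ satisfies the assumptions of Section 2.3, with all delays at least $1$. Let $a$ be the class it defines.

Summing $\xi$ counterclockwise around the marked points gives $a(\mathbf m)=\delta_j$ and $a(\mathbf m)=\mu$ respectively. To compute $a(\mathbf l)$ we follow a quadrant, as in Lemma 3.3. The lift of $H$ fixes $y=0$, and the lift of $V$ raises the vertical lines over $I_j$ by $v_j$. Thus $a(\mathbf l)=v_j$ at an entry.

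On the periodic orbit, $H$ moves the quadrant at $(i-1,1/K)$ to the quadrant at $(i,1/K)$ and raises it by $(K-1)\mu/K$, just as it does the adjacent middle edge. Then $V$ raises it by $v_{j_i}$. The total over one period is $(K-1)\mu+\sum k_jv_j=W$.

By (S4) the class $a$ takes the value $1$, so it is primitive. Lemma 2.3 gives $a\in\mathscr C$. ∎

Now suppose that the system is $N$-isolated. An arrow of $\bar V\bar H$ is *short* if its delay is less than $N$. For a small entry $j$, call the middle edges of its two steps *pivots*. Call the top edges of these steps, and the horizontal edges over $I_j$, *terminal*.

**Lemma 3.5.** *Every short arrow ends at a pivot or at a terminal edge. Exactly one arrow leaves a terminal edge, and it is a loop. From a given pivot there is at most one short arrow to a pivot, and it is a loop.*

*Proof.* An arrow of $\bar V\bar H$ consists of an arrow $e\to e'$ of $\bar H$ followed by an arrow $e'\to e''$ of $\bar V$. Suppose that it is short. Then $e'$ is not a middle edge, since arrows of $\bar H$ to middle edges have delay $(K-1)\mu/K\ge N$. In particular $e''$ is not the middle edge of an idle column. The first assertion now follows from $(*)$.

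A small entry is lower than both its neighbors, so $\bar V$ inserts nothing into horizontal edges over it. Hence terminal edges are fixed by both maps. This is the second assertion.

Suppose that $e$ and $e''$ are pivots in columns $c$ and $c''$. Then $e'$ is horizontal. Assume first that $c''$ is the step leaving a small entry $j$, so that $e'$ leaves $c''$. If $e'$ were in the upper row, the inserted loop would cross the top edge before $e''$, giving delay at least $v_{j+1}\ge N$. So $e'$ is in the lower row. Since $e\to e'$ has delay less than $N$, the path $\bar H(e)$ reaches $c''$ from $c$ without crossing an integer line. But $I_j$ contains an integer and lies immediately to the left of $c''$, and $c$ is not idle. Hence $c=c''$.

If $c''$ is the step entering $j$, the same reasoning shows that $e'$ enters $c''$ in the upper row. The part of $\bar H(e)$ from $c''$ to $c$ then crosses no integer line, since each crossing contributes $\mu/K\ge N$ to the delay. As $I_j$ lies immediately to the right of $c''$, again $c=c''$.

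In both cases $e'$ is determined and occurs once in $\bar H(e)$. The edge $e''$ occurs once in $\bar V(e')$, because the step is plain. ∎

*Proof of Theorem 3.1.* Part (1) follows from Lemmas 2.2, 3.3 and 3.4. At an end of a merge of size $q$ and height $v$, condition (S1) gives $v\mid a(\mathbf m)$, so this end contributes $v$ points of angle $q$. The closed surface is not a torus, since $W>\mu$.

For (2), let $E$ be the total number of arrows. There are at most $4Z^3$ edges, and each has an image of length at most $(Z^2+1)(4Z+1)$. So $E\le Z^C$.

By Lemma 3.5, a nonempty path of short arrows consists of a first arrow, repetitions of one loop, and possibly one more arrow followed by repetitions of another loop. Let $h\ge1/N$. Since all delays are at least $1$, the sum of $\exp(-h\cdot\mathrm{delay})$ over the paths of short arrows from a given edge, including the empty path, is at most
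$$3E^2(1-e^{-h})^{-2}\le 12E^2N^2 .$$
Cut an arbitrary path at the arrows that are not short. The sum over all paths then converges if $12E^3N^2e^{-hN}<1$. This holds for $h=C(\log Z)/N$, and Lemma 2.3 completes the proof. ∎

## 4. Applications

We give two constructions of systems. The first requires a type of large angle, and the second a type of large multiplicity. In both, $g$ is assumed larger than an absolute constant.

**Proposition 4.1.** *Let $(q,m)$ be a type of $\kappa$. Suppose that $\kappa$ has at most $k$ types of angle at most $Q$, where $k\ge1$, and put $D=k\log g$. If*
$$q\ge D^5\qquad\text{and}\qquad \log^2 g\le Q\le qm/D^6,$$
*then $\ell(\kappa)\le C(\log^2g)/Q$.*

We will use a single ring with plain steps and with $\mu\le4g$. Call a height *low* if it is at most $\mu/10$. Two entries of low heights $x,x'$ can be joined by either of the following strings, called *links*.

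| Link | Heights | Charges added | Contribution to $\sum k_j(v_j+\mu)$ |
|---|---|---|---|
| negative | $x,\ \mu-x-x',\ x'$ | $1,1,1$ | $4\mu$ |
| positive | $x,\ \mu-2x+x',\ \mu+x-x',\ x'$ | $1,2,3,1$ | $12\mu$ |

By (3.2), the interior entries of a link are regular. Their heights are at least $4\mu/5$. A link of sign $\pm$, together with its charges, contributes $\pm x'$ to the residue of $x$ and $\pm x$ to the residue of $x'$.

**Lemma 4.2.** *Let $y$ be low and let $c$ be an integer with $\gcd(c,y,\mu)=1$. One can contribute $c$ to the residue of an entry of height $y$ by adding $O(\log^2g)$ charges to it and attaching a string of $O(\log g)$ links that ends at height $1$. All new entries are regular. No extra charges are needed if $\gcd(c,y)=1$.*

We call this string a *tail*. It is empty if $y=1$.

*Proof.* Apply Iwaniec's theorem to the largest divisor of $y$ coprime to $\mu$. This gives $0\le i\le C\log^2g$ with $\gcd(c+i\mu,y)=1$. Add $i$ charges. It remains to contribute $c+i\mu$.

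If $y>1$, write $c+i\mu\equiv\pm x\pmod y$ with $1\le x\le y/2$, and attach a link of this sign to a new entry of height $x$. To make that entry regular we must contribute $\mp y$, which is coprime to $x$. Repeat, without extra charges, until the height is $1$. ∎

*Proof of Proposition 4.1.* Put $B=C_1D^2$, with $C_1$ to be fixed below. Call a prime *bad* if it divides $2q$ or one of the angles at most $Q$ occurring in $\kappa$. There are $O(D)$ bad primes. By Chebyshev's estimate there is a prime $u\in[q/(2B),q/B]$ that is not bad. Put $p=1$ if $m<D^2$, and otherwise choose a prime $p\in[m/2,m]$ that is not bad. Set
$$\mu=pu,\qquad N=\lfloor Q/(C_0\log g)\rfloor .$$
Then $\mu$ is odd, and
$$\mu\ge \frac{qm}{2C_1D^4}\ge\frac{D^2Q}{2C_1}\ge10Q.\tag{4.1}$$

We will arrange that $W=qp$, so that $(W,\mu)$ yields $p$ zeros of angle $q$. Remove these zeros from $\kappa$. We produce the remaining zeros by *blocks*, which are strings beginning and ending at height $1$.

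*Step 1: angles at most $Q$.* Make one block for each remaining type $(q',m')$ with $q'\le Q$. Put $w=q'm'$. The number $\gcd(w,m'+1)$ divides $q'$, so it is low and coprime to $\mu$.

If $w$ is low, join $1$ to $w$ by a positive link and attach a tail contributing $-(m'+1)$.

Otherwise start with the uncharged heights $1,w_1,w_2,\dots$, where $w_1=w$ and
$$w_2\equiv-(m'+1)\pmod{w_1},\qquad w_{i+1}\equiv-w_{i-1}\pmod{w_i}\quad(i\ge2),$$
using least positive residues. The greatest common divisor of consecutive $w_i$ is always $\gcd(w,m'+1)$. So they decrease strictly until one is low. Stop there and attach a tail that makes this entry regular.

In either case the entry $w$ has residue $-m'$, and it yields $m'$ zeros of angle $q'$. All other entries are regular.

*Step 2: angles greater than $Q$.* These require only two blocks. For such an angle $q'$, let $a(q')$ be the least prime not dividing it. Then
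$$1/q'<a(q')/q'<1/N .$$
Walk along the Farey sequence of order $2g$ from $0/1$ to $1/N$, recording denominators as uncharged heights. The interior entries recorded in this way are regular. We modify the walk by *jumps*: on arriving at $a(q')/q'$, we may continue from the successor of $1/q'$.

* If $q'$ is odd, then $a(q')=2$. The entry at the jump has residue $2^{-1}-1$, a unit modulo $q'$. It yields one zero of angle $q'$.
* If $q'$ is even, record the height $q'$ twice at the jump. The two residues are $a(q')^{-1}$ and $-1$. They yield two zeros of angle $q'$.

For the type $(q',m')$, jump on the first $m'$ arrivals if $q'$ is odd, and on the first $\lfloor m'/2\rfloor$ arrivals if $q'$ is even. The walk reaches $1/N$ after $O(g^3)$ steps. All its heights except the first are at least $N$. The last two are coprime, so a tail completes the block.

The zeros still missing have distinct even angles $q_1>q_2>\dots>Q$. Start a second block with $1,2g,2g-1,\dots$. Descend by $1$ until $q_1$, by $2$ until $q_2$, by $1$ until $q_3$, and so on. Each $q_i$ has residue $\pm1$, and the other interior entries are regular. Stop at the first height at most $Q$. The last two heights have greatest common divisor at most $2$, and $\mu$ is odd, so a tail completes this block too.

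*Step 3: the value of $W$.* Join the blocks cyclically by negative links between their ends. Let $W_0$ be the value of $W$ for this ring. By Theorem 3.1(1), the number
$$2g-2-p(q-1)+W_0-\gcd(W_0,\mu)$$
is even. Since $p$ and $\mu$ are odd, $qp-W_0$ is even.

For any odd low height $y$, the Chinese remainder theorem gives $c$ such that both $c$ and $\mu-c$ are coprime to $y$. Take an entry of height $y$ with one charge, and attach tails on its two sides contributing $c$ and $\mu-c$. All entries of this block are regular. Inserting it in the ring changes $W$ by $y+\mu$ modulo $4\mu$.

Sums of $48$ odd low heights cover all even classes modulo $4\mu$. So we can insert $48$ such blocks to obtain $W\equiv qp\pmod{4\mu}$.

So far we have used $O(k\log^2g)$ links and extra charges. For a suitable absolute constant $C_1$ we therefore have $W\le B\mu\le qp$. Insert further negative links between entries of height $1$ until $W=qp$. The zeros of the ring are now exactly those of $\kappa$.

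*Step 4: the entropy.* By (3.1), $K\le W/\mu+1\le2B+1$. So (4.1) gives $\mu/K\ge Q/C\ge N$. Every small entry is an end of a link and hence is charged. Its neighbors are interior entries of links, or entries of height at least $N$ from Steps 1 and 2. The ring is thus $N$-isolated, and Theorem 3.1 applies with $Z=Cg^3$. ∎

**Proposition 4.3.** *There is a constant $C_2$ with the following property. Put $r=r(\kappa)$. Suppose that every type of weight greater than $T$ has angle at most $\Lambda$, and that some type $(q,m)$ satisfies*
$$q\le\Lambda,\qquad m\ge C_2\Lambda r^2T\log g .$$
*If $T\ge C_2\Lambda^2r\log g$, then $\ell(\kappa)\le C\Lambda(\log g)/T$.*

*Proof.* Put $N=\lfloor T/(10\Lambda)\rfloor$. For $y\ge\max(x,N)$ we use rings $R(x,y)$ with $\mu=2y$ and heights
$$x,\quad h_0>h_1>\dots>h_s=y,\quad v=2(q-1)y-x,\quad y.$$
The entries $x$ and $v$ have charge $1$, and the others have charge $0$. The steps between the $h_i$ have slope $-x$, and the other steps are plain. We call $x$ the *parameter* of the ring.

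Here $W=2qy$, so $(W,\mu)$ yields $2y$ zeros of angle $q$. For $s\ge1$ the numbers $\delta_j$, in the displayed order, are
$$h_0-y-2x,\quad -h_0,\ 0,\dots,0,\ (2q-3)y,\quad -2v,\quad (2q-4)y .$$
So every entry except $x$ is regular, and $x$ has residue $h_0-y$. The same conclusion holds for $s=0$.

Rings with parameters $x_1,\dots,x_d$ can be merged along steps descending through an interval
$$[h,\ h+b(x_1+\dots+x_d)].$$
We specify the $h_i$ by listing these intervals. In a ring $R(x,y)$ they must be disjoint and lie at heights at least $y$. The gaps between them, and the gap between $y$ and the lowest one, must be multiples of $x$. These gaps become bundles of size $1$, and $h_0$ is the top of the highest interval. Then

$(**)$ the residue of the entry $x$ is the sum of the lengths of the intervals, modulo $x$.

Any connected family of this kind containing a ring of parameter $1$ can be made into an $N$-isolated system. Only (S3) needs attention. Inserting an uncharged entry of height $w+w'$ into a plain step from $w$ to $w'$ increases $L$ by $1$. The new entry is regular and no residue changes. We do this between $v$ and the last entry $y$ as often as needed.

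To bring a merge up to size $q$ we use *fillers*, which are new rings taking part in that merge only. A filler is $R(1,N)$ unless stated otherwise. In a merge of exponent $2$ with bottom height $h$, we may also use a filler $R(2,h)$. All entries of fillers are regular.

*Step 1: preparation.* Call a type *heavy* if its weight exceeds $T$, and *light* otherwise. The type $(q,m)$ is heavy. From each other heavy type with even angle and odd multiplicity, remove one zero and regard it as a light type.

Start with a base ring $R_0=R(2,N)$. For each heavy type of angle $q'$, reserve $q'$ rings $R(1,N)$. Attach one of them to $R_0$ by a merge of size $q$ and exponent $2$. These at most $r$ intervals have length $2(q+1)$, so they fit in $[N,2N)$ with the required even gaps.

*Step 2: light types.* For a light type $(q',m')$, take a new ring with parameter $x=q'm'$. We want its entry $x$ to have residue $m'$. The following recursion adds any prescribed amount to that residue.

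If $x\ge3$, perform three merges of size $q$. The first two have exponent $2$ and use $q-1$ fillers each, of which at most one has parameter $2$. The third has exponent $3$ and uses a new ring of parameter $x'$ together with $q-2$ fillers. Their total length is congruent modulo $x$ to
$$3x'+\varepsilon+7q-10,$$
where we may choose $\varepsilon\in\{0,2,4\}$. The numbers $3x'+\varepsilon$ with $1\le x'\le(x+4)/3$ include $5,6,\dots,x+4$. By $(**)$ we can therefore obtain any residue, with $x'<x$. Continue with the new ring, now prescribing that its entry $x'$ become regular.

After $O(\log g)$ rounds the parameter $x$ is $1$ or $2$. Merge this last ring with $R_0$ and $q-2$ fillers, with exponent $b\in\{1,2\}$. The length is congruent to $bq$ modulo $x$. If $q$ is odd, choose $b$ to give the prescribed residue. If $q$ is even, the residue in a ring of parameter $2$ can be switched by a merge of exponent $1$ with $q-1$ fillers. Perform such a merge beforehand if necessary.

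Place the intervals for this type in increasing order, leaving a gap $x$ between consecutive intervals of a ring with parameter $x$. For each ring of the recursion, let $y$ be the bottom of its first interval. The resulting stack has length $O(T+q\log g)=O(T)$.

Place the stacks for the different light types one above another, starting above $2T$. Translate each by $1$ if needed to make the gap in $R_0$ even. If $q$ is even, finish by making the entry $2$ of $R_0$ regular, as above.

*Step 3: counting and parity.* We have chosen $O(\Lambda r\log g)$ rings. All values of $y$ and all heights of merges are $O(rT)$. If $C_2$ is large, at most $m/2$ zeros of angle $q$ have been produced.

The zeros produced so far have even total order. This follows from Theorem 3.1(1), applied to the component of $R_0$ and to each unattached reserved ring. By Step 1, the heavy types other than $(q,m)$ also have even total order.

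If $q$ is odd, zeros of angle $q$ have even order. Since $\kappa$ has even total order, so do the light types together. Hence the entry $2$ of $R_0$ cannot yield a simple zero, and it is regular. If $q$ is even, that entry is regular by construction. The same count then shows that an even number of zeros of angle $q$ are missing.

*Step 4: heavy types.* For a heavy type of angle $q'$, let $m'$ be the number of zeros still missing. Then $m'\ge9N$, and $m'$ is even whenever $q'$ is even. So we can write
$$m'=2h+bq'\qquad\text{with } b\in\{1,2\},\quad h>2N .$$
Merge the $q'$ reserved rings along $[h,h+bq']$. This adds exactly $m'$ zeros of angle $q'$ and changes no other zeros, since these rings have parameter $1$.

We now have an $N$-isolated system whose zeros are those of $\kappa$. Theorem 3.1 applies with $Z=g^C$. ∎

*Proof of Theorems 1.1 and 1.2.* We begin with the lower bounds. Let $f$ realize $\ell(\kappa)$, let $S$ be the surface punctured at its zeros, and let $M$ be the mapping torus of $f|_S$. Kojima and McShane [KM18] proved that
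$$\operatorname{vol}(M)\le3\pi|\chi(S)|\log\lambda(f).$$
Here $|\chi(S)|\le4g-4$. Zeros of different orders lie in different orbits, so $M$ has at least $r=r(\kappa)$ cusps. By Adams [Ada88], $\operatorname{vol}(M)\ge v_3r$, where $v_3>1.01$ is the volume of the regular ideal tetrahedron. Thus $\ell(\kappa)\ge r/(38g)$. For $g\ge3$ there is a partition of $2g-2$ with at least $\sqrt g$ distinct parts, which gives the lower bound in Theorem 1.2.

For the upper bounds we may assume that $g$ is large, since only finitely many strata are excluded. Put $D=r\log g$.

Suppose first that $D^{26}\le g$. Set $T=g/D^{14}$ and $\Lambda=D^5$, so that $T\ge D^{12}$. If some type has weight greater than $T$ and angle greater than $\Lambda$, apply Proposition 4.1 with $k=r$ and $Q=T/D^6$. This gives $\ell(\kappa)\le CD^{22}/g$.

Otherwise, let $(q,m)$ be a type of maximal weight. Then $qm\ge g/r>T$, so $q\le\Lambda$ and $m\ge D^8T$. Proposition 4.3 gives $\ell(\kappa)\le CD^{20}/g$. In both cases
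$$\ell(\kappa)\le CD^{22}/g\le Cg^{-2/13},$$
which implies both upper bounds.

Suppose next that $D^{26}>g$. Then $r\ge g^{1/27}$, and some type has angle $q\ge r$. Put $Q=r^{1/8}$ and $k=\lfloor Q\rfloor$. There are at most $k$ types of angle at most $Q$, and $Q(k\log g)^6\le q$. Proposition 4.1 gives
$$\ell(\kappa)\le Cg^{-1/216}\log^2g\le Cg^{-1/250}.$$
Since $D^{26}/g>1$, both upper bounds follow in this case too. ∎

*Proof of Theorem 1.3.* The upper bound is Example 3.2.

Suppose that $g\,\ell(2g-2)$ is bounded along an infinite sequence of genera. Farb, Leininger and Margalit [FLM11, Theorem 1.1] proved that pseudo-Anosov maps with bounded $|\chi|\log\lambda$ have only finitely many mapping tori once their singularities are removed. Each such manifold has finitely many fibered cones. After passing to a subsequence, the punctured minimizers are therefore monodromies in a single fibered cone of a manifold $M$ with one boundary torus.

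Each of these fibers has one boundary circle, which is null-homologous in $M$. Only one slope on $\partial M$ has this property. By Theorem 2.1(2), the number of prongs at the puncture is the intersection number of this slope with a fixed multicurve on $\partial M$. So it does not depend on $g$. But it equals $4g-2$, a contradiction. ∎
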